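\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Hess}{\operatorname{Hess}}

\begin{document}

\begin{center}
\textbf{\large Partially hyperbolic Reeb flows on simply connected manifolds\\
and non-ergodic partially hyperbolic geodesic flows}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
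\end{center}

\begin{abstract}
We construct partially hyperbolic Reeb flows on infinitely many closed simply connected
$7$-manifolds, by resolving the singularities of the geodesic flows of complex hyperbolic
orbifolds. Each of these manifolds carries an open set of transitive Reeb flows with positive
metric entropy and no elliptic closed orbit. We also construct Riemannian metrics, in every even
dimension at least four, whose geodesic flows are partially hyperbolic and have a nonconstant
smooth first integral. Thus partial hyperbolicity of a geodesic flow implies neither
ergodicity nor transitivity.
\end{abstract}

\tableofcontents

\section{Introduction}

The Anosov property has two well known consequences for the geodesic flow of a closed manifold.
The first is dynamical: the flow is ergodic for the Liouville measure \cite{An}. The second is
topological: the manifold is aspherical and its fundamental group grows exponentially \cite{Kl}.
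It is natural to ask how much of this survives under partial hyperbolicity, where the
contracted and expanded subbundles are allowed to leave room for a central subbundle with weaker
behavior.

Carneiro and Pujals \cite{CP} gave the first partially hyperbolic geodesic flows which are not
Anosov, by deforming a locally symmetric metric of nonconstant negative curvature near a closed
geodesic. They also studied obstructions to partial hyperbolicity, and asked whether their
examples are ergodic and whether transitivity is compatible with conjugate points. De Jesus,
Pi\~neyr\'ua and Roma\~na obtained ergodic examples \cite{JPR1}, and later robustly transitive
examples with conjugate points \cite{JPR2}. Geodesic flows are Reeb flows of contact forms, and
Fisher and Hasselblatt \cite{FH} proved that an open and dense set of partially hyperbolic Reeb
flows is transitive.

All the examples in \cite{CP,JPR1,JPR2} live on unit tangent bundles of negatively curved
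manifolds, and none of them is known to be non-transitive. So these works leave open the
possibility that both consequences of the Anosov property persist in some form. We show that the
topological one fails completely for Reeb flows, and that the dynamical one fails already for
Riemannian geodesic flows.

\begin{thmA}
There are infinitely many pairwise non homotopy equivalent closed simply connected
$7$-manifolds which carry a contact form with partially hyperbolic Reeb flow.
\end{thmA}

These flows come from geodesic flows of orbifolds. Let $\B$ be the complex hyperbolic plane and
$\Gamma<PU(2,1)$ a cocompact lattice. A \emph{complex reflection} is a nontrivial element of
$PU(2,1)$ which fixes a complex geodesic pointwise. Let $\Gamma_r$ be the normal subgroup of
$\Gamma$ generated by its complex reflections. The unit tangent bundle $\Gamma\backslash U\B$ is a
contact orbifold, and it is singular when $\Gamma_r\neq 1$. The precise result is the following.

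\begin{thmB}
Let $\Gamma<PU(2,1)$ be a cocompact lattice and $O$ a neighborhood of the singular set of
$\Gamma\backslash U\B$. One can modify $\Gamma\backslash U\B$ and its canonical contact form inside
$O$ to obtain a smooth closed $7$-manifold $N$ with a smooth contact form, such that:
\begin{itemize}
\item[i.] the Reeb flow is partially hyperbolic, with $\dim E^s=\dim E^u=1$;
\item[ii.] $\pi_1(N)\cong\Gamma/\Gamma_r$;
\item[iii.] $b_2(N)\geq b_2(\Gamma\backslash\B)$.
\end{itemize}
\end{thmB}

Call a closed orbit \emph{elliptic} if all the eigenvalues of its linearized return map have
modulus one. Together with \cite{FH}, Theorem A gives:

\begin{corC}
On each manifold of Theorem A there is a nonempty $C^1$-open set of $C^2$ Reeb flows which are
transitive, have positive entropy for the contact volume, and have no elliptic closed orbit.
\end{corC}

\begin{remark}
As far as we know, these are the first partially hyperbolic Reeb flows on simply connected closed
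manifolds. We have not been able to make them geodesic flows of Riemannian metrics. Whether a
simply connected closed manifold can have a partially hyperbolic geodesic flow remains open
(see section \ref{s.further}).
\end{remark}

Our next theorem is Riemannian. By a \emph{line} in a complex, quaternionic or octonionic
hyperbolic space we mean a totally geodesic hyperbolic line over the same algebra. A
\emph{closed line} in a quotient is a closed embedded totally geodesic submanifold which is
locally a line.

\begin{thmD}
Let $(M,g_0)$ be a closed locally symmetric manifold of nonconstant negative curvature which
contains a closed line $C$. There are smooth metrics $g$, conformal to $g_0$, arbitrarily
$C^1$-close to $g_0$ and equal to $g_0$ outside an arbitrarily small neighborhood of $C$, whose
geodesic flow is partially hyperbolic and has a nonconstant smooth first integral. This flow has
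an invariant open neighborhood of $UC$ which is not dense. In particular it is neither
transitive nor ergodic.
\end{thmD}

\begin{remark}
Such pairs $(M,C)$ exist in every even dimension $2n\geq4$. The automorphisms of the Hermitian
form $\operatorname{diag}(-\sqrt2,1,\dots,1)$ with entries in $\Z[\sqrt2,i]$ give a cocompact
lattice in $PU(n,1)$. It contains the involution $\operatorname{diag}(1,1,-1,\dots,-1)$, whose
fixed set is a line. Let $M$ be the quotient by a torsion-free normal subgroup of finite index.
The involution acts on $M$, and one component of its fixed set is a closed line.
\end{remark}

\begin{remark}
Theorem D shows that the ergodicity question of \cite{CP} cannot be settled from partial
hyperbolicity alone, even for conformal and $C^1$-small deformations of the symmetric metric.
It says nothing about the particular examples of \cite{CP}, which are deformed along a closed
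geodesic and not along a closed line.
\end{remark}

The proof of Theorems A and B has the following steps:
\begin{itemize}
\item[1.] We observe that the singular set of $\Gamma\backslash U\B$ is a disjoint union of closed
invariant $3$-manifolds, and that they are tangent to both strong subbundles
(section \ref{s.sing}).
\item[2.] We put the contact form near them in a normal form, which is a rescaling of a flat
product (section \ref{s.normal}).
\item[3.] We change the contact form so that the dynamics normal to the singular set becomes
trivial, and we show that partial hyperbolicity is kept (section \ref{s.slow}).
\item[4.] The normal slice is a Kleinian singularity $\C^2/\Z_m$. We replace it by its Milnor
fiber, which is exact symplectic and simply connected (section \ref{s.smooth}).
\item[5.] We apply this to lattices generated by complex reflections
(sections \ref{s.latt} and \ref{s.finish}).
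\end{itemize}

Several ideas are borrowed. Deforming the weak directions in a thin tube while keeping the strong
ones is the method of \cite{CP}, and its conformal version is from \cite{JPR1}. Slowing down the
normal dynamics along the unit tangent bundle of a complex curve, in preparation for a surgery,
is due to Gogolev and Rodriguez Hertz \cite{GR}, who then blow up and obtain volume preserving
flows. Resolving quotient singularities to reach simply connected manifolds is the idea behind the
partially hyperbolic diffeomorphisms of Gogolev, Ontaneda and Rodriguez Hertz \cite{GOR}. The new
points are that the normal dynamics can be stopped entirely within the contact and the
Riemannian categories, and that the singularities can then be smoothed without losing the contact
form.

The article is organized as follows. Section \ref{s.prel} contains the definitions and a cone
criterion. Section \ref{s.sym} describes the symmetric geodesic flows and the lattices that we
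use. In section \ref{s.simply} we prove Theorems A and B and Corollary C. In section
\ref{s.nonerg} we prove Theorem D. The last section lists some questions.

\section{Preliminaries}\label{s.prel}

\subsection{Reeb flows and geodesic flows}

Let $\alpha$ be a contact form on $N$ and $\xi=\ker\alpha$. The Reeb vector field $X$ is defined
by $\alpha(X)=1$ and $\iota_Xd\alpha=0$. Its flow $\phi_t$ preserves $\alpha$, the contact volume
and the bundle $\xi\cong TN/\langle X\rangle$.

The geodesic flow of a Riemannian manifold $M$ is the Reeb flow of the canonical contact form on
the unit tangent bundle $UM$. At $v\in UM$ we identify $\xi$ with the pairs $(J,J')$ of vectors
orthogonal to $v$. The derivative of the flow is then given by the Jacobi equation
$J''+R_vJ=0$, where $R_v$ is the symmetric operator on $v^\perp$ whose quadratic form gives the
sectional curvatures of the planes containing $v$ (see \cite{Pa}).

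\subsection{Partial hyperbolicity}

\begin{definition}
A Reeb flow is \emph{partially hyperbolic} on a compact invariant set if over this set there are
a continuous invariant splitting $\xi=E^s\oplus E^c\oplus E^u$ into nonzero subbundles and
constants $c>0$, $0\leq\mu<\lambda$, such that for $t\geq0$
\[
\|d\phi_t|_{E^s}\|\leq ce^{-\lambda t},\qquad
\|d\phi_{-t}|_{E^u}\|\leq ce^{-\lambda t},\qquad
\|d\phi_{\pm t}|_{E^c}\|\leq ce^{\mu t}.
\]
If no set is mentioned, it is the whole manifold.
\end{definition}

\begin{remark}\label{r.paste}
Given $\lambda$ and $\mu$, the three subspaces at a point are determined by the growth of vectors
along its orbit. So if a flow is partially hyperbolic on each of finitely many compact invariant
sets, with the same $\lambda$ and $\mu$, then the splittings agree on the overlaps and the flow is
partially hyperbolic on the union.
\end{remark}

\subsubsection{A criterion by cone fields}

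\begin{lemma}\label{l.cone}
There is $\eta>0$ with the following property. Let $\phi_t$ be a Reeb flow on a closed manifold,
and let $\xi=P^u\oplus P^c\oplus P^s$ be a smooth splitting into nonzero subbundles, orthogonal
for some Euclidean metric on $\xi$. Let $\nabla_t$ be a covariant derivative along orbits which
preserves the metric and the splitting. Suppose that $w(t)=d\phi_tw(0)$ satisfies
$\nabla_tw=(D+\mathcal E)w$, where:
\begin{itemize}
\item[i.] $D$ preserves the splitting, $D=2$ on $P^u$, $D=-2$ on $P^s$, and
$|\langle Dw,w\rangle|\leq|w|^2$ on $P^c$;
\item[ii.] $\int_0^1\|\mathcal E(\phi_tx)\|\,dt\leq\eta$ for every $x$.
\end{itemize}
Then the flow is partially hyperbolic with $\lambda=7/4$ and $\mu=5/4$, and its invariant
subbundles have the dimensions of $P^s$, $P^c$ and $P^u$.
\end{lemma}

\begin{proof}
Let $G$ be the time-one solution operator of $\nabla_tw=Dw$. It preserves the splitting. It
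multiplies lengths by $e^2$ on $P^u$, by $e^{-2}$ on $P^s$, and by a factor in $[e^{-1},e]$ on
$P^c$. The solution operator from time $s$ to time $t$ has norm at most $e^{2|t-s|}$. By variation
of constants and Gronwall's inequality, $d\phi_1$ and its inverse differ from $G$ and $G^{-1}$ by
at most $e^2(e^\eta-1)$.

Put $a=1/100$. If $\eta$ is small, $d\phi_1$ maps the cone fields
\[
\{|w_c+w_s|\leq a|w_u|\},\qquad \{|w_s|\leq a|w_c+w_u|\}
\]
strictly into themselves, and expands the vectors of the first one by at least $e^{7/4}$. The
same holds for $d\phi_{-1}$ with $u$ and $s$ exchanged. A vector which lies in both wide cones is
expanded by at most $e^{5/4}$ under $d\phi_{\pm1}$. The usual cone criterion \cite{HP} gives the
splitting for $\phi_1$. It is invariant under every $\phi_t$ because it is determined by growth
rates.
\end{proof}

\section{Symmetric geodesic flows and their singular quotients}\label{s.sym}

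\subsection{The invariant subbundles}\label{s.bundles}

We normalize a symmetric space of nonconstant negative curvature so that its curvature ranges
over $[-4,-1]$. For a unit vector $v$ we have $v^\perp=A(v)\oplus B(v)$, with $R_v=-4$ on $A(v)$
and $R_v=-1$ on $B(v)$. These subspaces commute with parallel transport. The space
$\R v\oplus A(v)$ is tangent to the unique line through $v$. In the complex case
$A(v)=\R\, iv$, and the lines are the complex geodesics.

On $\xi$ we use the norm
\[
|(J,J')|^2=4|J_A|^2+|J'_A|^2+|J_B|^2+|J'_B|^2,
\]
where subscripts denote components. It makes the following subbundles orthogonal:
\begin{gather*}
P^u=\{(J,2J):J\in A(v)\},\qquad P^s=\{(J,-2J):J\in A(v)\},\\
P^c=\{(J,J'):J,J'\in B(v)\}.
\end{gather*}
The Jacobi equation reads $\nabla_tw=D_0w$, with $D_0(J,J')=(J',4J_A+J_B)$. Thus $D_0=2$ on $P^u$
and $D_0=-2$ on $P^s$. On $P^c$ it is the map $(J,J')\mapsto(J',J)$, which has norm one. We write
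$S$ for the operator equal to $D_0$ on $P^c$ and to zero on $\langle X\rangle\oplus P^u\oplus P^s$.

\subsection{The singular set}\label{s.sing}

Let $\Gamma<PU(2,1)$ be a cocompact lattice. A \emph{mirror} is the complex geodesic fixed by a
complex reflection in $\Gamma$. If $\gamma\neq1$ fixes a unit vector $v$, then it also fixes $iv$,
so it fixes the complex geodesic through $v$ pointwise. Hence $\Gamma$ acts freely on the
complement in $U\B$ of
\[
\Sigma=\bigcup_{C\text{ mirror}}UC .
\]
Mirrors may cross in $\B$, but \emph{the sets $UC$ are pairwise disjoint}, because a unit vector
is tangent to only one complex geodesic. They form a locally finite family, since $\Gamma$ acts
properly. As $\Gamma\backslash U\B$ is compact, it follows that there are finitely many orbits of
mirrors, that the stabilizer $\Gamma_C$ acts cocompactly on $UC$, and that the distance between
distinct sets $UC$ is bounded below.

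Along $UC$ we have $T(UC)=\langle X\rangle\oplus P^u\oplus P^s$, and $P^c$ is the
$d\alpha$-orthogonal complement of $P^u\oplus P^s$ in $\xi$.

\subsection{Lattices generated by complex reflections}\label{s.latt}

We use the following example of Deligne and Mostow \cite[Theorem 11.4]{DM}, for the weights
$(\frac25,\frac25,\frac25,\frac25,\frac25)$; see also \cite{Th}. There is a cocompact lattice
$\Gamma_1<PU(2,1)$ whose quotient $Z_1=\Gamma_1\backslash\B$ is the moduli space
$\overline{\mathcal M}_{0,5}$ of stable rational curves with five marked points. The map
$\B\to Z_1$ is branched with order $5$ along the ten boundary curves, which have normal crossings,
and nowhere else.

\begin{lemma}\label{l.latt}
There are cocompact lattices $\Gamma<PU(2,1)$ with $\Gamma=\Gamma_r$ and with
$b_2(\Gamma\backslash\B)$ arbitrarily large.
\end{lemma}

\begin{proof}
Forgetting a marked point gives a map $f:Z_1\to\PP^1$ with general fiber $\PP^1$. It has three
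singular fibers, over $0,1,\infty$, and each consists of two boundary curves meeting at a node.
The other four boundary curves are sections, and they avoid the nodes.

Let $q:\PP^1\to\PP^1$ have degree $d$, critical values in $\{0,1,\infty\}$, and local degrees $1$
or $5$. Such maps exist for $d=5^j$ and all $j$. Indeed, start from the identity, and at each step
precompose with a cyclic cover of degree $5$ branched over two unramified points of
$q^{-1}\{0,1,\infty\}$. At least three unramified points are available at every step.

Let $Z_q$ be the fiber product of $f$ and $q$. It is connected, and $Z_q\to Z_1$ is a covering of
orbifolds. To see this, use charts $(a,b)$ of $\B$. Near a singular fiber, $f=a^5$ away from the
node and $f=a^5b^5$ at the node. Over a critical point of $q$, passing to $Z_q$ adjoins the
function $a$ in the first case and $ab$ in the second. So $Z_q$ is locally the quotient of the same
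chart by a subgroup of the local group. Hence $Z_q=\Gamma\backslash\B$ for a subgroup
$\Gamma<\Gamma_1$ of finite index.

The charts also show that all point stabilizers in $\Gamma$ are generated by complex reflections,
except on the discrete set $P\subset\B$ lying over the nodes of the ramified fibers. Since
$\B\setminus P$ is simply connected, Armstrong's theorem \cite{Ar} says that the fundamental group
of $Z_q^\circ=\Gamma\backslash(\B\setminus P)$ is the quotient of $\Gamma$ by the subgroup generated
by the elements with a fixed point in $\B\setminus P$. That is,
$\pi_1(Z_q^\circ)=\Gamma/\Gamma_r$.

Now $Z_q^\circ$ is a connected complex manifold, so its fundamental group is generated by loops
which avoid the singular fibers. The complement of these fibers is a $\PP^1$-bundle over a
punctured sphere, so such loops are homotopic into a boundary section. That section extends to a
sphere in $Z_q^\circ$. Thus $\Gamma=\Gamma_r$.

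By the Riemann--Hurwitz formula there are $d+2$ singular fibers, so $\chi(Z_q)=4+(d+2)$. We have
$b_1(Z_q)=0$ because $\Gamma$ is generated by torsion, and $b_3(Z_q)=0$ by rational Poincar\'e
duality. Therefore $b_2(Z_q)=d+4$.
\end{proof}

\section{The simply connected example}\label{s.simply}

Fix a cocompact lattice $\Gamma<PU(2,1)$, and let $\alpha$ be the canonical contact form of $U\B$.

\subsection{The contact form near a mirror}\label{s.normal}

Let $C$ be a mirror. Its stabilizer $G_C$ in $PU(2,1)$ is isomorphic to $U(1,1)$. It is generated
by $Y=SU(1,1)$ and by the central circle $K$ of rotations around $C$, and
$G_C=(Y\times K)/\{\pm1\}$. We identify $K$ with $U(1)$ by its action on the normal line of $C$.

Fix $v_0\in UC$. The map $y\mapsto yv_0$ identifies $Y/\{\pm1\}$ with $UC$. Let $\alpha_Y$ be the
pullback of $\alpha$ to $Y$, and $X_Y$ its Reeb field. The flow of $X_Y$ is right multiplication by
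the transvections along the geodesic of $v_0$.

Let $V=P^c(v_0)$ and $\omega=d\alpha|_V$. Identify the normal line $B(v_0)$ with $\C$, and use on
$V$ the coordinates
\[
z_1=(J'+iJ)/\sqrt2,\qquad z_2=(\overline{J'}+i\overline J)/\sqrt2 .
\]
Then $\omega=\frac i2\sum dz_j\wedge d\bar z_j$, and $\kappa\in K$ acts by
$(\kappa z_1,\bar\kappa z_2)$. Let $\lambda_V=\frac i4\sum(z_jd\bar z_j-\bar z_jdz_j)$ be the radial
primitive of $\omega$, and let $\Delta_\delta=\{|z|\leq\delta\}$.

The bundle $P^c|_{UC}$ is $(Y\times V)/\{\pm1\}$, and $(a,\kappa)\in Y\times K$ acts on it by
$[y,z]\mapsto[ay,\kappa z]$. It carries the invariant contact form
\[
\beta=\alpha_Y+\lambda_V .
\]

\begin{lemma}\label{l.normal}
For some $\delta_0>0$ there is a $G_C$-equivariant embedding $\psi$ of
$(Y\times\Delta_{\delta_0})/\{\pm1\}$ onto a neighborhood of $UC$, equal to the identity on $UC$,
such that $\psi^*\alpha=\beta/H$. Here $H=H(z)$ is a positive $K$-invariant function with $H(0)=1$
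and $dH(0)=0$.
\end{lemma}

\begin{proof}
Let $\psi_0$ be the exponential map, restricted to $P^c|_{UC}$, of an invariant metric on $U\B$
for which $P^c$ is normal to $UC$. At the points of the zero section, $\psi_0^*\alpha=\beta$ and
$d\psi_0^*\alpha=d\beta$, by the last sentence of section \ref{s.sing}. So the forms
$\beta_t=(1-t)\beta+t\psi_0^*\alpha$ are contact near the zero section.

We follow the proof of Gray's theorem \cite[Theorem 2.2.2]{Ge}. There is a unique vector field
$W_t\in\ker\beta_t$ such that $\iota_{W_t}d\beta_t=-\dot\beta_t$ on $\ker\beta_t$. It is
$G_C$-invariant and vanishes on the zero section. Since $G_C$ is transitive on the zero section,
the flow of $W_t$ is defined up to time one on a tube of uniform radius. Let $\psi$ be the
composition of $\psi_0$ with the time-one map. Then $\psi^*\alpha=\beta/H$ for an invariant
positive function $H$, equal to $1$ on the zero section. Invariance means that $H$ depends only on
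$z$ and is $K$-invariant. Since $-1\in K$, it is even, so $dH(0)=0$.
\end{proof}

For a function $h(z)$ let $V_h$ be the vector field on $V$ with $\iota_{V_h}\omega=-dh$. If $h>0$,
the Reeb field of $\beta/h$ is the vector field $X_h$ with $\beta(X_h)=h$ and
$\iota_{X_h}d\beta=-dh$, that is,
\begin{equation}\label{e.reeb}
X_h=\big(h-\tfrac12dh(z)\big)X_Y+V_h ,
\end{equation}
where $dh(z)$ is the derivative of $h$ along the radial field. This formula is linear in $h$.

The map $\psi$ respects the contact structures, so at $z=0$ it sends the $V$-directions onto $P^c$.
Transvections realize parallel transport, so the trivialization of $P^c|_{UC}$ by the factor $V$
is parallel along the orbits in $UC$. Comparing (\ref{e.reeb}) for $h=H$ with the Jacobi equation,
we conclude that along $UC$
\begin{equation}\label{e.S}
dV_H(0),\text{ extended by zero on }TY,\text{ is the operator }S .
\end{equation}

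\subsection{The new contact form and its partial hyperbolicity}\label{s.slow}

Fix a smooth function $\chi_0:\R\to[0,1]$, equal to $0$ on $(-\infty,-1]$ and to $1$ on
$[0,\infty)$. For $\epsilon>0$ and $L\geq1$ define
\begin{equation}\label{e.chi}
\chi(r)=\chi_0\big(L^{-1}\log(r/\epsilon)\big).
\end{equation}
Then $\chi=0$ for $r\leq\epsilon e^{-L}$, $\chi=1$ for $r\geq\epsilon$, and
\begin{equation}\label{e.log}
r|\chi'(r)|+r^2|\chi''(r)|=O(1/L).
\end{equation}
From now on, the constants in $O(\cdot)$ do not depend on $\epsilon$ or $L$.

Choose $\psi$ for one mirror in each $\Gamma$-orbit and transport it by $\Gamma$ to the others. By
equivariance this gives well defined tubes and well defined functions $|z|$ and $H$ on them. Take
$\epsilon$ so small that the tubes $\{|z|\leq2\epsilon\}$ are defined, are pairwise disjoint and
project into $O$. Put
\[
H^*=1+\chi(|z|)(H-1).
\]
Let $\alpha^*=\beta/H^*$ on the tubes and $\alpha^*=\alpha$ elsewhere. This is a smooth
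$\Gamma$-invariant contact form with the same kernel $\xi$ as $\alpha$. It equals $\beta$ where
$|z|\leq\epsilon e^{-L}$.

\begin{proposition}\label{p.slow}
Let $\Gamma'<\Gamma$ be torsion-free of finite index. If $\epsilon$ is small and $L$ is large, the
Reeb flow of $\alpha^*$ on $\Gamma'\backslash U\B$ is partially hyperbolic, with $\lambda=7/4$,
$\mu=5/4$ and $\dim E^s=\dim E^u=1$.
\end{proposition}

\begin{proof}
Project the Levi-Civita connection to the bundles $A$ and $B$ over $U\B$, and let it act on both
components of $(J,J')$. Declaring $X$ parallel, we get a $PU(2,1)$-invariant connection $\nabla$ on
$U\B$. It preserves the norm and the splitting of section \ref{s.bundles}. Let $T$ be its torsion.
The linearized flow of any vector field $X^*$ is given by
\[
\nabla_tw=\nabla_wX^*+T(X^*,w).
\]
For $X^*=X$ and $w\in\xi$ the right side is $D_0w$.

Write the Reeb field of $\alpha^*$ as $X+W$. Then $W$ vanishes outside the tubes
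$\{|z|\leq\epsilon\}$. Inside them, by (\ref{e.reeb}),
\[
W=\big(k-\tfrac12dk(z)\big)X_Y+V_k,\qquad k=H^*-H=(\chi-1)(H-1).
\]
Since $H-1$ vanishes to second order at $0$, the estimate (\ref{e.log}) gives
\[
k=O(\epsilon^2),\qquad dk=O(\epsilon),\qquad d^2k=(\chi-1)\,d^2H(0)+O(\epsilon+1/L).
\]
Hence $W=O(\epsilon)$, the coefficient of $X_Y$ in $W$ has derivative $O(\epsilon)$, and
\[
dV_k=(\chi-1)\,dV_H(0)+O(\epsilon+1/L).
\]

Use the frame formed by left invariant fields on $Y$ and constant fields on $V$. The derivative of
$W$ in this frame differs from $\nabla W+T(W,\cdot)$ by $O(|W|)$. The matrix of $S$ at $(y,z)$
differs from its matrix at $(y,0)$ by $O(\epsilon)$. These estimates are uniform in $y$ by
invariance. With (\ref{e.S}) we obtain
\[
\nabla W+T(W,\cdot)=(\chi-1)S+O(\epsilon+1/L).
\]
So, setting $\chi=1$ outside the tubes, the new linearized flow on $\xi$ is
$\nabla_tw=(D+\mathcal E)w$ with
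\[
D=D_0+(\chi-1)S,\qquad \|\mathcal E\|=O(\epsilon+1/L).
\]
We have $D=2$ on $P^u$, $D=-2$ on $P^s$ and $D=\chi S$ on $P^c$. Since $0\leq\chi\leq1$ and
$\|S\|=1$, Lemma \ref{l.cone} applies.
\end{proof}

We fix such $\epsilon$ and $L$, and a number $0<\delta<\epsilon e^{-L}$. Near the tubes
$\{|z|\leq\delta\}$ the Reeb field of $\alpha^*$ is exactly $X_Y$. In particular these tubes are
invariant, and so is their complement.

\subsection{Smoothing the singularities}\label{s.smooth}

The group $\Gamma\cap K$ is the group $\Z_m$ of $m$-th roots of unity, for some $m\geq2$ depending
on the mirror.

\begin{lemma}\label{l.milnor}
There are a compact simply connected $4$-manifold $F$ with boundary, an action of $K/\Z_m$ on $F$,
and an invariant $1$-form $\lambda_F$ with $d\lambda_F$ symplectic, such that a neighborhood of the
boundary in $(F,\lambda_F)$ is equivariantly isomorphic to a neighborhood of the boundary in
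$(\Delta_\delta/\Z_m,\lambda_V)$.
\end{lemma}

\begin{proof}
By scaling we may assume $\delta=1$. The map $z\mapsto(x_1,x_2,x_3)=(z_1^m,z_2^m,z_1z_2)$
identifies $\C^2/\Z_m$ with the surface $Q_0=\{x_1x_2=x_3^m\}\subset\C^3$. It is equivariant for
the action $\kappa\cdot x=(\kappa^mx_1,\bar\kappa^mx_2,x_3)$.

For a real function $f$ put $\lambda[f]=\frac i4(\bar\partial f-\partial f)$. Then
$\lambda_V=\lambda[|z|^2]$, and $d\lambda[f]$ is symplectic wherever $f$ is strictly
plurisubharmonic. Let $\rho=|x_1|^2+|x_2|^2+|x_3|^2$ and $\sigma=(1+\rho)/20$. Both $\sigma$ and
$|z|^2$ are $K$-invariant and strictly plurisubharmonic on $Q_0\setminus\{0\}$. Near the origin
$\sigma>|z|^2$, while for $\frac12\leq|z|\leq1$ we have $\sigma\leq\frac15<|z|^2$.

Let $\Psi$ be a regularized maximum of $\sigma$ and $|z|^2$ on $\{|z|\leq1\}$
\cite[Lemma I.5.18]{De}. It is $K$-invariant and strictly plurisubharmonic off the origin. It
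equals $|z|^2$ near $\{|z|=1\}$, and it equals $\sigma$ on $Q_0\cap\{\rho\leq4\rho_0\}$ for some
small $\rho_0>0$.

Choose a smooth function $b$ equal to $1$ on $[0,\rho_0]$ and to $0$ on $[2\rho_0,\infty)$. For
small $t>0$, replace $Q_0\cap\{\rho\leq3\rho_0\}$ by
\[
Q_t=\{x_1x_2-x_3^m=t\,b(\rho),\ \rho\leq3\rho_0\},
\]
and call $F$ the result. Where $\rho\leq\rho_0$, the set $Q_t$ is a smooth complex surface. Where
$\rho_0\leq\rho\leq3\rho_0$, it is $C^1$-close to a compact smooth part of $Q_0$, and it equals
$Q_0$ for $\rho\geq2\rho_0$. So $F$ is a smooth manifold, and the form $d\lambda[\sigma]$ of $\C^3$
is symplectic on $Q_t$. Define $\lambda_F$ to be $\lambda[\sigma]$ on $Q_t$ and $\lambda[\Psi]$ on
the rest of $F$. The two definitions agree where $2\rho_0\leq\rho\leq3\rho_0$, and the whole
construction is $K$-invariant.

The hypersurfaces $\{\rho=\text{const}\}$ and $\{|z|=1\}$ of $Q_0$ are transverse to the radial
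flow of $\C^2$. So $F$ is obtained by attaching a collar to $Q_t\cap\{\rho\leq\rho_0\}$. This set
is the Milnor fiber of $x_1x_2-x_3^m$, which has the homotopy type of a bouquet of $2$-spheres
\cite[Theorem 6.5]{Mi}. Hence $F$ is simply connected.
\end{proof}

Let $\widetilde\Gamma_C\subset Y\times K$ be the preimage of $\Gamma_C$, and let $\Lambda$ be its
projection to $Y$. Since $K$ is compact, $\Lambda$ is discrete. It is cocompact by section
\ref{s.sing}. The kernel of $\widetilde\Gamma_C\to\Lambda$ is $\{1\}\times\Z_m$, so the second
projection induces a homomorphism $\Lambda\to K/\Z_m$. The image of the tube $\{|z|\leq\delta\}$ in
$\Gamma\backslash U\B$ is therefore the flat bundle
\[
\Lambda\backslash\big(Y\times\Delta_\delta/\Z_m\big)
\]
over the closed $3$-manifold $\Lambda\backslash Y$, with the form $\alpha_Y+\lambda_V$.

We replace it by
\[
N_C=\Lambda\backslash(Y\times F),\qquad\text{with the form }\alpha_Y+\lambda_F .
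\]
This is a manifold, because $\Lambda$ acts freely on $Y$. The form is $\Lambda$-invariant. It is
contact because $d\lambda_F$ is symplectic, and its Reeb field is $X_Y$. By Lemma \ref{l.milnor},
the old and the new piece agree near their boundaries, together with their forms.

Do this for one mirror in each orbit. Let $N^\circ$ be the quotient by $\Gamma$ of the complement
of the open tubes $\{|z|<\delta\}$. We obtain a smooth closed contact manifold
\[
N=N^\circ\cup\bigcup_CN_C .
\]

\subsection{Finishing the proof of Theorems A and B and of Corollary C}\label{s.finish}

\begin{proof}[Proof of Theorem B]
(i) The sets $N^\circ$ and $N_C$ are compact and invariant. The splitting given by Proposition
\ref{p.slow} is determined by growth rates, so its lift to $U\B$ is $\Gamma$-invariant and
descends to $N^\circ$. On $N_C$ the flow is the quotient of the product of the geodesic flow on $Y$
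with the identity of $F$. Modulo the flow direction, it expands one direction of $Y$ at rate
$e^{2t}$ and contracts one at rate $e^{-2t}$. On the tangent spaces of the fibers $F$ it is an
isometry, for any $K$-invariant metric. So it is partially hyperbolic on $N_C$ with $\lambda=7/4$
and $\mu=5/4$. Remark \ref{r.paste} gives partial hyperbolicity on $N$.

(ii) The manifold $U\B$ has the homotopy type of $S^3$, and $\Sigma$ is a closed submanifold of
codimension $4$. So $U\B\setminus\Sigma$ is simply connected, and so is the complement of the
tubes. Since $\Gamma$ acts freely there, $\pi_1(N^\circ)=\Gamma$.

The piece $N_C$ is a bundle over $\Lambda\backslash Y$ with simply connected fiber, so
$\pi_1(N_C)=\pi_1(\Lambda\backslash Y)$. Its boundary is a bundle over the same base with fiber
$S^3/\Z_m$. Hence $\pi_1(\partial N_C)\to\pi_1(N_C)$ is onto, and its kernel is the image of
$\pi_1(S^3/\Z_m)$. In $\pi_1(N^\circ)=\Gamma$ this last group maps onto $\Gamma\cap K$, up to
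conjugacy. By van Kampen's theorem, attaching $N_C$ divides the fundamental group by the normal
closure of $\Gamma\cap K$. Every complex reflection in $\Gamma$ is conjugate into one of these
groups, so $\pi_1(N)=\Gamma/\Gamma_r$.

(iii) Collapsing the complement of an invariant collar gives an equivariant map
$F\to\Delta_\delta/\Z_m$ which is the identity near the boundary. These maps define a map
$N\to\Gamma\backslash U\B$ of degree one. The target is a closed oriented orbifold and satisfies
rational Poincar\'e duality, so this map is injective on rational cohomology.

Let $\Gamma'$ be a torsion-free normal subgroup of finite index. The Gysin sequence of the
$S^3$-bundle $\Gamma'\backslash U\B\to\Gamma'\backslash\B$ shows that the projection is an
isomorphism on $H^2(\,\cdot\,;\Q)$. Taking invariants under $\Gamma/\Gamma'$ gives
$b_2(\Gamma\backslash U\B)=b_2(\Gamma\backslash\B)$.
\end{proof}

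\begin{proof}[Proof of Theorem A]
Apply Theorem B to the lattices of Lemma \ref{l.latt}. The resulting manifolds are simply
connected, and their second Betti numbers are unbounded.
\end{proof}

\begin{proof}[Proof of Corollary C]
Fisher and Hasselblatt \cite[Theorem 1.1 and Corollary 1.3]{FH} prove that, among the partially
hyperbolic $C^r$ contact flows on a closed manifold, the transitive ones contain a $C^1$-open and
$C^1$-dense set. Partial hyperbolicity is a $C^1$-open condition, and by Theorem A it holds for
some Reeb flow on $N$. So there is a nonempty $C^1$-open set of $C^2$ Reeb flows which are
partially hyperbolic and transitive. Along $E^u$ every orbit has a positive Lyapunov exponent. This
excludes elliptic closed orbits, and it gives positive entropy by Pesin's formula \cite{Pe}.
\end{proof}

\section{The non-ergodic geodesic flow}\label{s.nonerg}

Let $(M,g_0)$ and $C$ be as in Theorem D, with the normalization of section \ref{s.bundles}. In
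the first subsection we describe the tube around $C$ and define the new metric. In the second we
prove partial hyperbolicity, and in the third we find the first integral.

\subsection{The new metric and its properties}\label{s.metric}

Let $r$ be the distance to $C$. Fix $r_0$ smaller than the normal injectivity radius, and let
$\pi:\{r<r_0\}\to C$ be the nearest point projection. Call \emph{vertical} the vectors tangent to
its fibers, and \emph{horizontal} the vectors orthogonal to them. Let $\Pi$ be the orthogonal
projection onto the vertical space.

If $\nu$ is a unit normal vector of $C$, then $TC\subset B(\nu)$ and $A(\nu)$ is normal to $C$.
Solving the Jacobi equation along the geodesic of $\nu$ gives the following facts.
\begin{itemize}
\item[a.] The horizontal space is the parallel translate of $TC$ along the normal geodesic, so it
is tangent to a line. For a horizontal vector $w$ we have $|w|=\cosh r\,|d\pi(w)|$.
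\item[b.] $\Hess(r^2)=2\Pi+O(r)$, and $\Hess(r^2)(v,v)\geq2|\Pi v|^2$.
\item[c.] The flow of the horizontal lift of a vector field on $C$ preserves $r$ and maps fibers
isometrically to fibers.
\end{itemize}
For (b), the eigenvalues of $\Hess(r^2)$ are $2r\tanh r$ on the horizontal space, and $2$,
$2r\coth r$ and $4r\coth2r$ on the vertical space. For (c), this flow is the parallel transport of
the normal bundle, read through the exponential map. Parallel transport along a curve of $C$ is
realized in the universal cover by isometries preserving the lift of $C$.

Take $\chi$ as in (\ref{e.chi}), with $\epsilon<r_0/2$, and put $\zeta=1-\chi(r)$. Thus $\zeta=1$
near $C$ and $\zeta=0$ for $r\geq\epsilon$. Define
\[
g=e^{2u}g_0,\qquad u=-\zeta\,r^2 .
\]
By (\ref{e.log}) and (b),
\begin{equation}\label{e.u}
u=O(\epsilon^2),\qquad du=O(\epsilon),\qquad \Hess u=-2\zeta\,\Pi+O(\epsilon+1/L).
\end{equation}
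In particular $g\to g_0$ in the $C^1$ topology as $\epsilon\to0$.

\subsection{Partial hyperbolicity of the geodesic flow of $g$}

\subsubsection{Geodesics transversal to the line}

The curvature changes by an amount of order one in the tube $\{r\leq\epsilon\}$. The next lemma
shows that the geodesics which are not almost horizontal spend little time there. Let
$\mathbf 1_\epsilon$ be the indicator function of this tube.

\begin{lemma}\label{l.time}
For every unit speed $g$-geodesic $\gamma$,
\[
\int_0^1\mathbf 1_\epsilon(\gamma(t))\,|\Pi\gamma'(t)|^2\,dt=O(\epsilon).
\]
\end{lemma}

\begin{proof}
Let $f=\epsilon\sqrt{r^2+\epsilon^2}$. Then $|df|\leq\epsilon$. Using (b) and
$|dr(v)|\leq|\Pi v|$, its Hessian for $g_0$ satisfies
\[
\Hess f(v,v)\geq\Big(\frac{\epsilon}{(r^2+\epsilon^2)^{1/2}}
-\frac{\epsilon r^2}{(r^2+\epsilon^2)^{3/2}}\Big)|\Pi v|^2
=\frac{\epsilon^3}{(r^2+\epsilon^2)^{3/2}}\,|\Pi v|^2 .
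\]
This is nonnegative, and it is at least $\frac13|\Pi v|^2$ when $r\leq\epsilon$.

Multiply $f$ by a fixed cutoff function of $r$, equal to $1$ for $r\leq r_0/2$ and to $0$ near
$r=r_0$. This gives a function $\hat f$ on $M$ with $d\hat f=O(\epsilon)$, whose Hessian is
$O(\epsilon)$ on $\{r\geq r_0/2\}$. The Hessians of $\hat f$ for $g$ and for $g_0$ differ by
$O(|du||d\hat f|)=O(\epsilon^2)$. Therefore
\[
(\hat f\circ\gamma)''\geq\tfrac13\mathbf 1_\epsilon|\Pi\gamma'|^2-O(\epsilon),\qquad
(\hat f\circ\gamma)'=O(\epsilon).
\]
Integrating over $[0,1]$ proves the lemma.
\end{proof}

\subsubsection{Preservation of the cone fields}

\begin{proposition}\label{p.riem}
If $\epsilon$ is small and $L$ is large, the geodesic flow of $g$ is partially hyperbolic.
\end{proposition}

\begin{proof}
The two metrics are conformal, so $v^\perp=A(v)\oplus B(v)$ is also an orthogonal splitting for
$g$. Let $\Pi_A$ and $\Pi_B$ be its projections. Define $P^u$, $P^c$, $P^s$ and the norm on $\xi$
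by the formulas of section \ref{s.bundles}, using $g$.

The connections of $g$ and $g_0$ differ by $O(\epsilon)$. So along a $g$-geodesic the covariant
derivatives of $\Pi_A$ and $\Pi_B$ are $O(\epsilon)$. Let $\nabla_t$ be the covariant derivative of
$g$, projected to $A$ and $B$. It preserves the norm and the splitting, and it differs from the
covariant derivative of $g$ by $O(\epsilon)$.

By the formula for the curvature of a conformal metric and (\ref{e.u}), for a $g$-unit vector $v$
and $w\perp v$,
\[
R_vw=-4w_A-w_B-(\Hess u\,(w))^\perp-\Hess u(v,v)\,w+O(\epsilon^2)|w| ,
\]
where $\perp$ denotes the projection to $v^\perp$. If $v$ is horizontal, then by (a) the horizontal
space is $\R v\oplus A(v)$ and the vertical space is $B(v)$. Since $B(v)$ depends smoothly on $v$,
for a general $v$ in the tube the compression of $\Pi$ to $v^\perp$ is $\Pi_B+O(|\Pi v|)$. Using
(\ref{e.u}) again,
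\[
R_v=-4\Pi_A-(1-2\zeta)\Pi_B+O\big(\epsilon+1/L+\mathbf 1_\epsilon|\Pi v|\big).
\]
So the Jacobi equation of $g$ is $\nabla_tw=(D+\mathcal E)w$, where
\[
D(J,J')=\big(J',\,4J_A+(1-2\zeta)J_B\big),\qquad
\|\mathcal E\|=O\big(\epsilon+1/L+\mathbf 1_\epsilon|\Pi v|\big).
\]
We have $D=2$ on $P^u$ and $D=-2$ on $P^s$. For $w=(J,J')\in P^c$,
\[
|\langle Dw,w\rangle|=(2-2\zeta)\,|\langle J,J'\rangle|\leq|w|^2 .
\]
By Lemma \ref{l.time} and the Cauchy--Schwarz inequality,
$\int_0^1\|\mathcal E\|\,dt=O(\sqrt\epsilon+1/L)$ along every orbit. Lemma \ref{l.cone} applies.
\end{proof}

\subsection{The first integral and the end of the proof of Theorem D}

We work on the cotangent bundle of the tube. Let $H_v(p)$ be the square of the $g_0$-norm of the
restriction of the covector $p$ to the vertical space. Let $e_1,\dots,e_l$ be the horizontal lifts
of a local orthonormal frame of $C$, and put
\[
I(p)=\sum_jp(e_j)^2 .
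\]
This does not depend on the frame. By (a), the geodesic flow of $g$ is generated by the Hamiltonian
\[
\mathcal H=\tfrac12\,e^{-2u}\Big(H_v+\frac{I}{\cosh^2r}\Big).
\]
By (c), each function $p(e_j)$ Poisson commutes with $H_v$ and with every smooth function of $r^2$.
So does $I$. Since $u$ depends only on $r$, it follows that $I$ is constant along $g$-geodesics for
as long as they stay in the tube.

Let $r_1=\epsilon e^{-L}$, so that $u=-r^2$ for $r\leq r_1$. On unit vectors with $r\leq r_1$ we
have
\[
I\leq\theta(r):=e^{-2r^2}\cosh^2r ,
\]
with equality for horizontal vectors. We have $\theta(0)=1$, and $\theta$ is strictly decreasing
because $(\log\theta)'=2\tanh r-4r<0$ for $r>0$. Consider the open set
\[
\mathcal U=\{v\in UM:\ r<r_1,\ I(v)>\theta(r_1)\}.
\]
It contains $UC$, where $I=1$. An orbit starting in $\mathcal U$ cannot reach $r=r_1$ in the future
or in the past, since there $I\leq\theta(r_1)$. So $\mathcal U$ is invariant. It projects into the
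tube, so it is not dense.

Finally, choose a smooth function $\varphi$ with $\varphi(1)=1$ which vanishes on a neighborhood of
$(-\infty,\theta(r_1)]$. The function $\varphi(I)$ has compact support in $\mathcal U$. Extended by
zero, it is a nonconstant smooth first integral on $UM$. Together with Proposition \ref{p.riem},
this proves Theorem D. \qed

\section{Further remarks and questions}\label{s.further}

The surgery of section \ref{s.simply} is local in phase space. It only affects geodesics which pass
very close to a mirror and are almost tangent to it. A smoothing of the orbifold metric would also
affect the geodesics which cross a mirror at a definite angle, and our estimates do not control
them. This is why Theorem A does not produce a Riemannian metric.

\begin{question}
Is there a simply connected closed Riemannian manifold with partially hyperbolic geodesic flow?
\end{question}

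The examples in Theorems A and D have dimension $3$ modulo $4$ as contact manifolds.

\begin{question}
Is there a partially hyperbolic Reeb flow on a simply connected closed $5$-manifold? Is there one
on a standard contact sphere?
\end{question}

The flows built in section \ref{s.simply} are not transitive, since the pieces $N_C$ are invariant.
The perturbations given by Corollary C are transitive.

\begin{question}
Can these perturbations be chosen stably ergodic?
\end{question}

\begin{thebibliography}{JPR2}

\bibitem[An]{An} D. V. Anosov, \emph{Geodesic flows on closed Riemannian manifolds of negative
curvature}, Trudy Mat. Inst. Steklov. 90 (1967).

\bibitem[Ar]{Ar} M. A. Armstrong, \emph{The fundamental group of the orbit space of a
discontinuous group}, Proc. Cambridge Philos. Soc. 64 (1968), 299--301.

\bibitem[CP]{CP} F. Carneiro, E. Pujals, \emph{Partially hyperbolic geodesic flows}, Ann. Inst.
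H. Poincar\'e Anal. Non Lin\'eaire 31 (2014); arXiv:1110.1050.

\bibitem[De]{De} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book,
Institut Fourier, 2012.

\bibitem[DM]{DM} P. Deligne, G. D. Mostow, \emph{Monodromy of hypergeometric functions and
non-lattice integral monodromy}, Publ. Math. IH\'ES 63 (1986), 5--89.

\bibitem[FH]{FH} T. Fisher, B. Hasselblatt, \emph{Accessibility and centralizers for partially
hyperbolic flows}, Ergodic Theory Dynam. Systems 42 (2022); arXiv:2007.04352.

\bibitem[Ge]{Ge} H. Geiges, \emph{An introduction to contact topology}, Cambridge University
Press, 2008.

\bibitem[GOR]{GOR} A. Gogolev, P. Ontaneda, F. Rodriguez Hertz, \emph{New partially hyperbolic
dynamical systems I}, Acta Math. 215 (2015); arXiv:1407.7768.

\bibitem[GR]{GR} A. Gogolev, F. Rodriguez Hertz, \emph{Surgery for partially hyperbolic dynamical
systems II. Blow-up of a complex curve}, arXiv:1912.12695.

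\bibitem[HP]{HP} B. Hasselblatt, Ya. Pesin, \emph{Partially hyperbolic dynamical systems},
Handbook of Dynamical Systems 1B, Elsevier, 2006, 1--55.

\bibitem[JPR1]{JPR1} Y. de Jesus, L. P. Pi\~neyr\'ua, S. Roma\~na, \emph{Partially hyperbolic
geodesic flow via conformal deformation}, arXiv:2410.21519.

\bibitem[JPR2]{JPR2} Y. de Jesus, L. P. Pi\~neyr\'ua, S. Roma\~na, \emph{Robust transitivity of
geodesic flows from metrics with conjugate points}, arXiv:2607.03319.

\bibitem[Kl]{Kl} W. Klingenberg, \emph{Riemannian manifolds with geodesic flow of Anosov type},
Ann. of Math. 99 (1974), 1--13.

\bibitem[Mi]{Mi} J. Milnor, \emph{Singular points of complex hypersurfaces}, Ann. of Math. Studies
61, Princeton University Press, 1968.

\bibitem[Pa]{Pa} G. Paternain, \emph{Geodesic flows}, Progress in Mathematics 180, Birkh\"auser,
1999.

\bibitem[Pe]{Pe} Ya. Pesin, \emph{Characteristic Lyapunov exponents and smooth ergodic theory},
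Russian Math. Surveys 32 (1977), 55--114.

\bibitem[Th]{Th} W. Thurston, \emph{Shapes of polyhedra and triangulations of the sphere}, Geom.
Topol. Monogr. 1 (1998), 511--549.

\end{thebibliography}

\end{document}
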